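\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Asc}{\operatorname{Asc}}
\newcommand{\Des}{\operatorname{Des}}
\newcommand{\type}{\operatorname{type}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Triangulating the $d$-Torus with $2^{d/2+o(d)}$ Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct combinatorial triangulations of the $d$-dimensional torus with $2^{d/2+o(d)}$ vertices. This halves the exponent in the bound $2^{d+1}-1$ of K\"uhnel and Lassmann. The construction joins several periodic Voronoi tilings by means of height functions on the colored Cayley graph of the affine symmetric group. We also verify that the exponent cannot be lowered further. Thus the least number of vertices of a triangulated $d$-torus has exponential growth rate exactly $\sqrt2$.
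\end{abstract}

{\bf Key words.} ~ Minimal triangulations, torus, graphicahedron, Cayley graphs, random lattices.

{\bf MSC 2020.} ~ Primary: 57Q15. Secondary: 52B70, 05C25, 11H31.

\section{Introduction}

This paper concerns the least number $\mu(d)$ of vertices in a combinatorial triangulation of the torus $T^d=\R^d/\Z^d$. The $7$-vertex triangulation of $T^2$ goes back to M\"obius. In 1988, K\"uhnel \& Lassmann~\cite{KL} extended it to a series of $d$-tori with $2^{d+1}-1$ vertices, dual to tessellations by permutahedra (see also \cite{CD}). Lutz~\cite[Conjecture~21]{Lutz} conjectured that this series is vertex-minimal, and Lee, Lim \& Nevo~\cite{LLN} have recently confirmed the case $d=3$. In general, the cup length argument of Arnoux \& Marin~\cite{AM} gives a quadratic lower bound. For real projective space the corresponding number is now known to be $\exp(d^{1/2+o(1)})$, by Adiprasito, Avvakumov \& Karasev~\cite{AAK} and Frick et al.~\cite{Frick}. Here we determine the order of growth for the torus:
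\[ \mu(d)=2^{d/2+o(d)} . \]
Our main contribution is the upper bound.

We use permutahedral tessellations of tori. These are closely related to the graphicahedron of Araujo-Pardo et al.~\cite{graph}, whose faces are the components of the subgraphs obtained from a Cayley graph of $S_n$ by deleting some colors. For the $n$-cycle it is a tessellation of $T^{n-1}$ (see \cite{sym}). We take a fixed number of such tori and multiply them by a large number of {\em blocks}, each a torus of fixed dimension. A block carries several tilings with few tiles. None of them is dual to a simplicial complex, but at each point most of them are free of defects. The permutahedral tessellations let us pass from one tiling to another without creating cells that fail to be balls. The reason is a dichotomy for their faces: if few colors are deleted, the face is so large that every usable tiling appears on it, while if many are deleted, the deleted colors together locate a point in nearly every block.

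Several ideas are borrowed. Vertices that are precise in a few blocks and coarse in the rest occur in \cite{AAK}. The constant $\sqrt2$ enters as the typical length of a sum of two unit vectors, as in lattice coding (see \cite{EZ}, and \cite{ZV} for list decoding). Lemma~\ref{manifold} uses Minty's parametrization of monotone graphs~\cite{Minty}. The argument for sharpness is a discrete analogue of the descent along stable hypersurfaces of Schoen \& Yau~\cite{SY}.

Section~\ref{cells} collects what we need from piecewise linear topology. Sections~\ref{cayley} and~\ref{tilings} prepare the two ingredients, a function on the Cayley graph and the tilings of a block. In Section~\ref{complex} we combine them into a periodic decomposition of euclidean space and prove that its cells are balls. Section~\ref{count} passes to the torus and counts vertices, and Section~\ref{sharp} shows that the exponent is best possible.

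\section{Cells and triangulations}
\label{cells}

Our reference for piecewise linear (PL) topology is Rourke \& Sanderson~\cite{RS}. A {\em triangulation\/} of a space is a simplicial complex homeomorphic to it. A triangulation of a PL manifold is {\em combinatorial\/} if the homeomorphism is PL. Manifolds may have boundary unless they are called closed.

We use two standard facts. First, a collapsible compact PL manifold is a PL ball (Whitehead; see \cite[Chapter~3]{RS}). Second, if $Y$ is a polyhedron and $Y\times\R^m$ is a PL manifold, then so is $Y$, because links in $Y$ occur as links of simplices in $Y\times\R^m$.

\begin{lemma}\label{generic}
Let $Y$ be a compact PL manifold, let $g_1,\ldots,g_m$ be PL functions on $Y$, and let $J_0\subseteq\{1,\ldots,m\}$. For almost all $a\in\R^m$, the set
\[ \{y\in Y\mid g_i(y)=a_i \ (i\in J_0),\ \ g_i(y)\geq a_i\ (i\notin J_0)\} \]
is empty or a PL manifold of dimension $\dim Y-|J_0|$. Its boundary consists of those of its points that lie in $\partial Y$ or satisfy $g_i=a_i$ for some $i\notin J_0$.
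\end{lemma}

\begin{proof}
For each set $J$ of indices, triangulate $Y$ and a large cube in $\R^J$ so that $g_J:=(g_i)_{i\in J}$ is simplicial. For almost all $a$, no $a_J$ lies in a simplex of dimension less than $|J|$. Given a point of our set, let $J$ consist of the indices with $g_i=a_i$ there. A simplicial map is locally a product over the interior of a top-dimensional simplex. So near this point $Y$ has the form $Y_0\times\R^J$, with $g_J-a_J$ as the projection. Then $Y_0$ is a PL manifold, and our set is locally $Y_0\times[0,\infty)^{J\setminus J_0}$.
\end{proof}

A {\em ball complex\/} on a polyhedron is a locally finite family of PL balls, called {\em cells}, whose interiors partition the polyhedron and whose boundaries are unions of cells. It has the {\em intersection property\/} if any two cells are disjoint or meet in a cell. The next lemma is the usual pulling triangulation, applied to the dual complex.

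\begin{lemma}\label{pull}
If a closed PL $d$-manifold carries a ball complex with the intersection property and with $N$ cells of dimension $d$, then it has a combinatorial triangulation with $N$ vertices.
\end{lemma}

\begin{proof}
The order complex of the poset of cells is a combinatorial triangulation. In it, the chains of cells strictly above a given cell form the link of a simplex, and hence a PL sphere. So the dual blocks form a ball complex with the opposite poset. This complex has $N$ vertices. It also has the intersection property, since any family of cells with an upper bound has a least upper bound.

Order the $N$ vertices. By induction on dimension we triangulate each dual cell $D$, without new vertices, so that (i) $D$ is a cone whose apex is its least vertex, and (ii) no interior simplex of $D$ has all its vertices in a proper face of $D$. By (ii) and the intersection property, simplices interior to different cells have different vertex sets. Thus the result is a simplicial complex at every stage.

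Let $v$ be the least vertex of $D$. The simplices of the sphere $\partial D$ that avoid $v$ form a PL ball. The cone over this ball with apex $v$ is a ball with boundary $\partial D$, and we identify it with $D$. Then (i) holds. The interior simplices are the joins $v*\tau$ that do not belong to $\partial D$. If all vertices of a join $v*\tau$ lie in a proper face $D'$, then $\tau\subseteq D'$ by (ii) and the intersection property, and so $v*\tau$ is a simplex of $D'$ by (i). This proves (ii) for $D$.
\end{proof}

\section{The Cayley graph of a cycle}
\label{cayley}

Let $k\geq2$ and $n:=k^7$. The hyperplanes $t_p-t_q\in\Z$ cut the space $E:=\R^n/\R(1,\ldots,1)$ into a simplicial complex $\Sigma$, the Coxeter complex of type $\widetilde A_{n-1}$. Its vertices form the lattice $\Lambda_\Sigma:=\Z^n/\Z(1,\ldots,1)$, and its edge vectors are represented by $0/1$-vectors. The {\em type\/} of a vertex is its coordinate sum modulo $n$. Each {\em chamber\/} (maximal simplex) has one vertex of each type.

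Join two chambers by an edge of color $a$ if they differ only in their vertices of type $a$. This gives the Cayley graph of the affine symmetric group. Modulo the type-preserving translations it becomes the Cayley graph of $S_n$ defined by the $n$-cycle (see \cite{sym}). As in the graphicahedron, the chambers containing a simplex $\sigma$ form a component of the graph left after deleting the colors in $\type(\sigma)$.

For a chamber $c$ and $p<q$, let $m_{pq}(c)$ be the value of $\lfloor t_p-t_q\rfloor$ in the interior of $c$. Write $c\leq c'$ if $m_{pq}(c)\leq m_{pq}(c')$ for all $p<q$, and put
\[ \ell(c):=\sum_{p<q}m_{pq}(c),\qquad h(t):=\sum_{p<q}(t_p-t_q),\qquad \xi:=(n,n-1,\ldots,1). \]
Then $|\ell(c)-h(t)|\leq\binom n2$ for $t\in c$. Adjacent chambers differ in just one $m_{pq}$. Let $\Asc(c)$ and $\Des(c)$ be the sets of colors of the edges leading up and down from $c$, respectively. These two sets partition $\Z/n\Z$.

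For $t$ in the relative interior of a simplex $\sigma$, let $c^\pm(\sigma)=c^\pm(t)$ be the chamber that contains $t\pm\varepsilon\xi$ for small $\varepsilon>0$.

\begin{lemma}\label{interval}
Every chamber $c\supseteq\sigma$ satisfies $c^-(\sigma)\leq c\leq c^+(\sigma)$. Both $\Des(c^-(\sigma))$ and $\Asc(c^+(\sigma))$ are contained in $\type(\sigma)$.
\end{lemma}

\begin{proof}
If $t_p-t_q\notin\Z$, then $m_{pq}$ is the same for all $c\supseteq\sigma$. Otherwise it takes two values, the smaller at $c^-(\sigma)$ and the larger at $c^+(\sigma)$. The second claim follows, since an edge with color outside $\type(\sigma)$ leads to another chamber containing $\sigma$.
\end{proof}

It takes many steps to climb from a chamber with few ascents to one with few descents. Put $\Delta:=\binom{k^5}{3}$, and note that $\Delta/n^2\to\infty$ as $k\to\infty$.

\begin{lemma}\label{far}
If $c\leq c'$, $|\Asc(c)|\leq k$ and $|\Des(c')|\leq k$, then $\ell(c')-\ell(c)\geq\Delta$.
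\end{lemma}

\begin{proof}
For $t$ inside a chamber, read the indices of the points $t_p$ around the circle $\R/\Z$ in the positive direction. The facets of the chamber correspond to the consecutive pairs $p,q$ of this cyclic word. On crossing a facet, $t_p$ overtakes $t_q$, so the crossing is an ascent exactly when $p<q$. Hence the word of $c$ splits into at most $k$ decreasing runs, and that of $c'$ into at most $k$ increasing runs. Some $k^5$ indices $p_1<p_2<\cdots$ therefore lie in a single run of each word.

For any three of them, $p<q<r$, we have $m_{pr}=m_{pq}+m_{qr}$ at $c$ and $m_{pr}=m_{pq}+m_{qr}+1$ at $c'$. So the nonnegative integers $e_{pq}:=m_{pq}(c')-m_{pq}(c)$ satisfy $e_{pr}=e_{pq}+e_{qr}+1$. This gives $e_{p_ip_j}\geq j-i-1$, and the sum of these bounds over $i<j$ is $\Delta$.
\end{proof}

\begin{lemma}\label{gamma}
There is a translation-invariant function $\gamma$ from the chambers to $[0,1]$ such that\\
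(a) $\gamma(c)=1$ if $|\Asc(c)|\leq k$, and $\gamma(c)=0$ if $|\Des(c)|\leq k$;\\
(b) $\gamma(c')\geq\gamma(c)-(\ell(c')-\ell(c))/\Delta$ whenever $c\leq c'$.
\end{lemma}

\begin{proof}
Let $\gamma(c)$ be the maximum of $0$ and the numbers $1-(\ell(c)-\ell(c_0))/\Delta$, where $c_0\leq c$ and $|\Asc(c_0)|\leq k$. Now apply Lemma~\ref{far}.
\end{proof}

\section{Periodic tilings}
\label{tilings}

In this section we work in $\R^s$, with unit ball $B$. Fix $\rho_0>\sqrt2$ and choose
\[ \sqrt2<\alpha<\rho_1<\rho<\min(\rho_0,3/2). \]
Then choose $\zeta>0$ so small that $m:=(1-\zeta)\alpha^2/2$ exceeds $1$ and
\begin{equation}\label{zeta}
\alpha<(1-\zeta)\rho,\qquad 1+4\zeta\leq\alpha^2,\qquad
\max_{\alpha^2\leq y\leq4}\,y\bigl(1-(1-\zeta)^2y/4\bigr)<1 .
\end{equation}
None of these constants depends on $s$.

Let $\Lambda$ be a lattice. We shall separate two tiles by a hyperplane whenever the vector $g$ between their centers is too long, or is not the unique shortest vector in $g+\Lambda$. The normals of these hyperplanes form the set
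\[ {\cal N}(g):=\begin{cases}
\Bigl\{g+\dfrac{\alpha^2-|g|^2}{\ip g\lambda}\,\lambda \Bigm| 0\neq\lambda\in\Lambda,\ |g-\lambda|\leq|g|\Bigr\} & \text{if } |g|\leq\alpha,\\[2ex]
\{\alpha^2g/|g|^2\} & \text{if } \alpha<|g|\leq2,\\
\emptyset & \text{if } |g|>2.
\end{cases} \]
In the first case $\ip g\lambda\geq|\lambda|^2/2$. Always ${\cal N}(-g)=-{\cal N}(g)$, and $\ip g\nu=\alpha^2$ for $\nu\in{\cal N}(g)$. To measure how much is cut off, let $F(y)$ be the proportion of points $u\in B$ for which $\ip u\nu>m$ holds for some $w\in y+\Lambda$ and some $\nu\in{\cal N}(u+w)$.

We use the mean value formula of Siegel~\cite{Siegel} and Rogers~\cite{Rogers}. Let $\Lambda$ be a Haar-random lattice of covolume $V$ in $\R^s$, let $j<s$, and let $f\geq0$ be measurable on $(\R^s)^j$. Then the sum of $f$ over the linearly independent $j$-tuples in $\Lambda$ has expectation $V^{-j}\int f$.

\begin{lemma}\label{lattice}
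There are constants $L$ and $\kappa>0$ such that, for all large $s$, some lattice $\Lambda$ of covolume $\rho^s\vol B$ has the following properties.\\
(a) Every nonzero vector of $\Lambda$ has length greater than $1$.\\
(b) Every ball of radius $\rho_1$ contains at most $L$ points of $\Lambda$.\\
(c) $\int_{\R^s/\Lambda}F\leq e^{-\kappa s}\vol B$.\\
(d) $F(y)\leq e^{-\kappa s}$ for every $y$.
\end{lemma}

\begin{proof}
We show that a random lattice satisfies (a), (b) and (c) with probability tending to $1$, and then deduce (d). Property (a) fails with probability at most $\rho^{-s}$.

For (b), fix $\rho_2\in(\rho_1,\rho)$ and a $(\rho_2-\rho_1)$-net of $\rho_1B$ with at most $C^s$ points, where $C$ is a constant. Fix $j$ with $C(\rho_2/\rho)^j<1$. Suppose a ball of radius $\rho_1$ contains $j+1$ affinely independent lattice points. Translating one of them to the origin, we find $j$ linearly independent lattice vectors within $\rho_2$ of a net point. This has probability at most $C^s(\rho_2/\rho)^{js}$. Otherwise the lattice points in any such ball span fewer than $j$ dimensions, and by (a) there are at most $L:=4^j$ of them.

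For (c), note that a cap of $B$ at distance $a$ from the origin lies in a ball of radius $\sqrt{1-a^2}$. So the proportion $\chi(\nu)$ of points $u\in B$ with $\ip u\nu>m$ satisfies
\[ \chi(\nu)\leq\max(0,1-m^2/|\nu|^2)^{s/2}\leq\bigl(|\nu|/(2m)\bigr)^s . \]
The substitution $g=u+w$ gives $\int_{\R^s/\Lambda}F\leq\int_{\R^s}\sum_{\nu\in{\cal N}(g)}\chi(\nu)\,dg$. If $\alpha<|g|\leq2$, then $m/|\nu|=(1-\zeta)|g|/2$, so (\ref{zeta}) yields $\chi(\nu)\leq(a_0/|g|)^s$ with a constant $a_0<1$. These $g$ contribute at most $sa_0^s\vol B$.

If $|g|\leq\alpha$ and $\nu$ comes from $\lambda$, write $g=g_1\lambda/|\lambda|+g'$ with $g'\perp\lambda$, and put $y:=|g'|^2$. The corresponding components of $\nu$ are $(\alpha^2-y)/g_1$ and $g'$. Since $g_1^2\leq\alpha^2-y$, we have
\[ g_1^2\,y\,|\nu|^2=y\bigl((\alpha^2-y)^2+g_1^2y\bigr)\leq\alpha^2y(\alpha^2-y)\leq\alpha^6/4 . \]
As $g_1\geq|\lambda|/2$ and $\chi\leq1$, it follows that
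\[ \chi(\nu)\leq\Bigl(\frac{\alpha}{(1-\zeta)\,|\lambda|\,|g'|}\Bigr)^{s-2}. \]
Integrate this over $0\leq g_1\leq\alpha$, $|g'|\leq\alpha$ and $|\lambda|\leq2\alpha$, and divide by the covolume. The unit ball in $\R^{s-1}$ has volume at most $s\vol B$. So the expected contribution of these $g$ is $O(s^3)\,\bigl(\alpha/((1-\zeta)\rho)\bigr)^s\vol B$. Now (c) follows from (\ref{zeta}) and Markov's inequality.

For (d), fix $y$ and put $\eta:=(m-1)/10$. Call $u\in B$ {\em exceptional\/} if some $w\in y+\Lambda$ satisfies either
\[ |w|\leq\alpha \text{ and } |\ip uw|>\eta, \qquad\text{or}\qquad |w|>\alpha \text{ and } |u+w|\leq\alpha. \]
By (b), the first kind fills at most $2L$ caps at distance at least $\eta/\alpha$ from the origin. For the second kind, put $\delta:=(\rho_1-\alpha)/3$ and translate the set of points $u$ belonging to $w$ by $\delta w$. Since $\alpha<|w|\leq3$, the translated point is within $\rho_1$ of $-w$, and
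\[ |u+\delta w|^2=(1-\delta)|u|^2+\delta|u+w|^2-\delta(1-\delta)|w|^2\leq1-\delta+\delta^2\alpha^2<1 . \]
So the translates lie in a ball of constant radius less than $1$, and by (b) they cover no point more than $L$ times. Hence the exceptional points form an exponentially small proportion of $B$.

Finally, suppose that $u$ is not exceptional and that $\ip u\nu>m$, where $g=u+w$ and $\nu\in{\cal N}(g)$. If $|g|>\alpha$, then $\ip ug>(1-\zeta)|g|^2/2>m$. This gives $|w|^2<1+4\zeta\leq\alpha^2$ and $\ip uw>m-1$, a contradiction. If $|g|\leq\alpha$, then $w$ and $w-\lambda$ are both within $\alpha$ of $-u$, and hence both have length at most $\alpha$. Thus $|\ip uw|\leq\eta$ and $|\ip u\lambda|\leq2\eta$. The coefficient of $\lambda$ in $\nu$ is at most $2\alpha^2\leq9/2$, so $\ip u\nu\leq1+\eta+9\eta=m$, again a contradiction. This proves (d), after decreasing $\kappa$.
\end{proof}

Under (a), every $\nu\in{\cal N}(g)$ satisfies $|\nu|^2\leq4\alpha^4+\alpha^2$, and so $|\nu|\leq5$. The next lemma provides the tilings of a block. In it, $\varphi_i$ measures how close a point is to a defect of the $i$-th tiling.

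\begin{lemma}\label{layers}
Let $s$ be large, let $\Lambda$ be as in Lemma~\ref{lattice}, and put $M:=s^3$. For $i=1,\ldots,M$ there are a union $P_i$ of at most $\rho_0^s$ cosets of $\Lambda$ and a $\Lambda$-periodic PL function $\varphi_i\geq0$ on $\R^s$ with the following properties.\\
(a) For $p\in P_i$, the Voronoi cell $V_i(p)$ of $p$ in $P_i$ lies in $p+B$, and $\varphi_i$ is convex on it.\\
(b) $\frac1M\sum_i\varphi_i(x)\leq1/s$ for every $x$.\\
(c) Let $U_i(p):=\{x\in V_i(p)\mid\varphi_i(x)<1\}$. For $p\in P_i$ and $q\in P_j$, there is at most one $\lambda\in\Lambda$ such that $U_i(p)$ meets $U_j(q)+\lambda$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ so small that $m':=m+5\varepsilon<\alpha^2/2$, $\rho<(1-3\varepsilon)\rho_0$ and $(1-3\varepsilon)^{-2}<e^{\kappa/2}$. Put $N:=\lceil(\rho/(1-3\varepsilon))^s\rceil$ and $\theta:=N/\rho^s$. Let each $P_i$ consist of $N$ uniformly random cosets, all chosen independently. Fix an $\varepsilon$-net of $\R^s/\Lambda$ with at most $(2\rho/\varepsilon)^s$ points.

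By Lemma~\ref{lattice}(b), the probability that $P_i$ has no point within $1-2\varepsilon$ of a given point is at most $\exp(-\theta(1-2\varepsilon)^s/L)$, which is doubly exponentially small. So, with probability tending to $1$, every $V_i(p)$ lies in $p+(1-\varepsilon)B$.

For $j\neq i$, say that $j$ {\em cuts\/} $i$ at a net point $x_0$ if there are $p\in P_i$, $q\in P_j$ and $\nu\in{\cal N}(q-p)$ with $|x_0-p|\leq1$ and $\ip{x_0-p}\nu>m$. Suppose that $3s$ indices are cut at $x_0$, and join each of them to one index that cuts it. No subgraph of the resulting graph has more edges than vertices, so the graph is $3$-colorable. Hence there is a set $J$ of $s$ indices, each cut by an index outside $J$.

Fix $J$ and condition on the sets $P_j$ with $j\notin J$. Let $Y$ be the sum of $F(q-x_0)$ over their cosets $q+\Lambda$. The indices in $J$ are then cut from outside $J$ independently, each with probability at most $\theta Y$. By Lemma~\ref{lattice}, $Y$ is a sum of independent terms in $[0,e^{-\kappa s}]$, and $\Ex Y\leq M\theta e^{-\kappa s}$. In the expansion of $Y^s$, each factor is either a new term or repeats an earlier one. This gives $\Ex(Y^s)\leq(\Ex Y+se^{-\kappa s})^s$. So $3s$ indices are cut at $x_0$ with probability at most
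\[ \bigl(M\theta(M\theta+s)e^{-\kappa s}\bigr)^s\leq e^{-\kappa s^2/2}. \]
With probability tending to $1$, this happens at no net point.

Let $W_i$ be the union of the boundaries of the cells $V_i(p)$. The distribution of the sets $P_i$ is invariant under independent translations, and $s+1$ generically translated hyperplanes have no common point. So almost surely no point lies in $s+1$ of the sets $W_i$. Fix sets $P_i$ with all three properties. By compactness there is an $\varepsilon'>0$ such that no point is within $\varepsilon'$ of $s+1$ of the sets $W_i$.

Put $C:=5/(\alpha^2/2-m')$, a constant greater than $1$. For $x\in V_i(p)$, let $\varphi_i(x)$ be the maximum of the numbers
\[ 0,\qquad C\Bigl(1-\frac{\dist(x,\partial V_i(p))}{\varepsilon'}\Bigr),\qquad \frac{\ip{x-p}\nu-m'}{\alpha^2/2-m'}, \]
where $\nu$ runs over the finitely many vectors in the sets ${\cal N}(q-p)$ with $q\in P_j$ and $j\neq i$. This function is convex and PL on the cell, is at most $C$, and equals $C$ on the boundary. So $\varphi_i$ is well defined on $\R^s$, and (a) holds. If $\varphi_i(x)>0$, then either $x$ is within $\varepsilon'$ of $W_i$, or $i$ is cut at the net point nearest to $x$. Thus $\sum_i\varphi_i(x)\leq4sC$, which gives (b).

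For $i=j$, (c) holds because $U_i(p)$ lies in the interior of $V_i(p)$. Let $i\neq j$, let $x\in U_i(p)\cap U_j(q)$, and put $g:=q-p$, so that $|g|\leq2$. Any $\nu\in{\cal N}(g)$ would satisfy $\ip{x-p}\nu<\alpha^2/2$ and $\ip{x-q}{-\nu}<\alpha^2/2$, contrary to $\ip g\nu=\alpha^2$. So ${\cal N}(g)$ is empty, and $g$ is the unique shortest vector in $g+\Lambda$. This proves (c).
\end{proof}

\section{The cell complex}
\label{complex}

Fix $s$, $\Lambda$, $M$, $P_j$ and $\varphi_j$ as in Lemma~\ref{layers}, and put $\psi_j:=2-s\varphi_j$. Then $\psi_j$ is concave on the cells $V_j(p)$, and the mean of $\psi_1,\ldots,\psi_M$ is at least $1$ everywhere. We first replace $\psi_j$ by two functions with opposite convexity properties.

\begin{lemma}\label{envelope}
There are a PL function $\omega$ on $\R^s$, $\Lambda$-periodic PL functions $f_j^-,f_j^+$ $(1\leq j\leq M)$, and a number $K'\geq3$ such that\\
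(a) $f_j^-+\omega$ is convex on $\R^s$, and $f_j^++\omega$ is concave on each $V_j(p)$;\\
(b) $|f_j^--\psi_j|\leq0.1$ and $|f_j^+/K'-\psi_j|\leq0.1$.
\end{lemma}

\begin{proof}
For $K>0$ and a lattice $Y\supseteq\Lambda$, define
\begin{align*}
\omega(x)&:=K|x|^2-K\dist(x,Y)^2,\\
f_j^-(x)+\omega(x)&:=K|x|^2+\max_{y\in Y}\bigl(\psi_j(y)-K|x-y|^2\bigr),\\
f_j^+(x)+\omega(x)&:=K|x|^2-K\dist(x,P_j)^2+K'\psi_j(x).
\end{align*}
The first two expressions are locally finite maxima of affine functions. On each $V_j(p)$, the third is $K'\psi_j$ plus an affine function. This gives (a). Since $\psi_j$ is Lipschitz, (b) holds if we take first $K$ large, then $Y$ fine, and then $K'$ large.
\end{proof}

We now choose the remaining parameters, in the following order. Let $\cal F$ be a $\Lambda$-periodic subdivision of $\R^s$ into convex polytopes that refines all $M$ Voronoi tilings, and on whose cells $\omega$ and all $f_j^\pm$ are affine. Let $N_0$ be its number of $s$-cells modulo $\Lambda$, and let $C_0$ be an upper bound for all $|f_j^+-f_j^-|$. Choose an integer $r\geq2$ with $N_0^{M/r}\leq2$. Then choose a multiple $k$ of $r$ so large that, with $n$ and $\Delta$ as in Section~\ref{cayley} and with $A:=10n^2$,
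\begin{equation}\label{parameters}
AC_0/\Delta\leq0.5\qquad\text{and}\qquad 2AC_0(1-1/r)^k\leq0.1 .
\end{equation}
Finally, let $\beta$ be any positive multiple of $\binom n{n/r}$. Let $I_1,\ldots,I_\beta$ be a list in which every subset of $\Z/n\Z$ of size $n/r$ occurs equally often. The indices $b=1,\ldots,\beta$ are the {\em blocks}. Only $\beta$ will tend to infinity.

For a chamber $c$ and a block $b$, put
\[ \gamma_b(c):=\begin{cases}1&\text{if } I_b\cap\Asc(c)=\emptyset,\\ 0&\text{if } I_b\cap\Des(c)=\emptyset,\\ \gamma(c)&\text{otherwise.}\end{cases} \]
For a function $f$ on $\R^s$ and $x=(x_1,\ldots,x_\beta)\in(\R^s)^\beta$, write $\bar f(x):=\frac1\beta\sum_bf(x_b)$.

\begin{definition}
The $j$-th height of a chamber $c$ at $x\in(\R^s)^\beta$ is
\[ H_j(x,c):=\min\bigl(G_j(x,c),\ \ell(c)+A\bar f_j^+(x)+0.1\bigr), \]
where
\[ G_j(x,c):=\ell(c)+\frac A\beta\sum_b\Bigl((1-\gamma_b(c))f_j^-(x_b)+\gamma_b(c)f_j^+(x_b)\Bigr). \]
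\end{definition}

\begin{lemma}\label{heights}
(a) If $c\leq c'$, then $H_j(x,c)\leq H_j(x,c')$.\\
(b) For every $x$ there is a $j$ with $H_j(x,c)\geq\ell(c)+0.8A$ for all $c$.\\
(c) If $H_j(x,c)\neq G_j(x,c)$, then $G_j(x,c)\leq\ell(c)+0.4A$.\\
(d) If $H_j(x,c)\geq\ell(c)+0.6A$, then $\varphi_j(x_b)<1$ for all but at most $3\beta/s$ blocks.
\end{lemma}

\begin{proof}
A given set of at least $k$ colors is missed by a proportion at most $(1-1/r)^k$ of the sets $I_b$. By Lemma~\ref{gamma}(a), $\gamma_b(c)\neq\gamma(c)$ therefore holds for a proportion at most $2(1-1/r)^k$ of the blocks. So (\ref{parameters}) gives
\begin{equation}\label{approx}
\Bigl|G_j(x,c)-\ell(c)-A\bigl((1-\gamma(c))\bar f_j^-(x)+\gamma(c)\bar f_j^+(x)\bigr)\Bigr|\leq0.1 .
\end{equation}

Suppose that $\bar f_j^+(x)\geq\bar f_j^-(x)$. Then $H_j=G_j$ at $x$. For $c<c'$, Lemma~\ref{gamma}(b), (\ref{parameters}) and (\ref{approx}) give
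\[ G_j(x,c')-G_j(x,c)\geq0.5\,(\ell(c')-\ell(c))-0.2>0 . \]
Suppose instead that $\bar f_j^+(x)<\bar f_j^-(x)$. Then $H_j(x,c)$ is within $0.1$ of $\ell(c)+A\bar f_j^+(x)$, so it again increases with $c$. In this case Lemma~\ref{envelope}(b) gives $K'(\bar\psi_j-0.1)<\bar\psi_j+0.1$ at $x$. Hence $\bar\psi_j(x)<0.2$ and $\bar f_j^-(x)<0.3$. Together with (\ref{approx}), this proves (a) and (c).

For (b), take $j$ with $\bar\psi_j(x)\geq1$. Then the first case applies, and $\bar f_j^+(x)\geq\bar f_j^-(x)\geq0.9$. If the conclusion of (d) fails, then $\bar\psi_j(x)\leq-1$. Both $\bar f_j^\pm(x)$ are then negative, so $H_j(x,c)\leq\ell(c)+0.1$.
\end{proof}

Our manifold is the joint graph of the $M$ heights, with all jumps filled in:
\[ X:=\bigl\{(x,t,z)\in(\R^s)^\beta\times E^M\times\R^M \bigm| H_j(x,c^-(t_j))\leq z_j\leq H_j(x,c^+(t_j))\text{ for all }j\bigr\}. \]
By Lemmas~\ref{interval} and~\ref{heights}(a), $X$ is a closed subpolyhedron. Translations in $n\Lambda_\Sigma$ preserve types. So $\Lambda^\beta\times(n\Lambda_\Sigma)^M$ acts on $X$: the element $(\lambda,u)$ adds $\lambda$ to $x$, $u_j$ to $t_j$, and $h(u_j)$ to $z_j$. Put
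\[ d:=s\beta+(n-1)M . \]

\begin{lemma}\label{manifold}
The map $(x,t,z)\mapsto(x,t_1+z_1\xi,\ldots,t_M+z_M\xi)$ is a PL homeomorphism from $X$ onto $(\R^s)^\beta\times E^M\cong\R^d$. It turns the above action into that of a lattice of translations of rank $d$.
\end{lemma}

\begin{proof}
Fix $x$, $j$ and $y\in E$. As $a$ runs over $\R$, the intervals
\[ [H_j(x,c^-(y-a\xi)),\ H_j(x,c^+(y-a\xi))] \]
trace the graph of a non-increasing step function with its jumps filled in. Exactly one $a$ lies in its own interval. So the map is bijective. It is the restriction of a linear map, and it is proper because $z_j-h(t_j)$ is bounded on $X$ and $h(\xi)>0$. For the last claim, note that $u\mapsto u+h(u)\xi$ is a linear automorphism of $E$.
\end{proof}

Next we cut $X$ into cells. Order the vertices of each simplex of $\Sigma$ by their types $0,\ldots,n-1$, and let $T$ be the resulting staircase triangulation of $\Sigma^M$. Its vertices are the tuples $v=(v_1,\ldots,v_M)$ of vertices of $\Sigma$. Let $D(v)$ be the set of points of $E^M$ at which $v$ has the largest barycentric coordinate, ties allowed. For a simplex $\tau$ of $T$, the set $D(\tau):=\bigcap_{v\in\tau}D(v)$ is the dual block of $\tau$ in the barycentric subdivision.

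Put $\theta_{v,j}:=h(v_j)+e_{v,j}$. Here the numbers $e_{v,j}\in[-1,1]$ depend only on $j$ and on $v$ modulo $(n\Lambda_\Sigma)^M$, and they will be chosen generically. Then
\begin{equation}\label{offset}
|\ell(c)-\theta_{v,j}|\leq n^2=0.1A\qquad\text{whenever $v_j$ is a vertex of $c$.}
\end{equation}

A {\em label\/} is a pair $(v,i)$, where $v$ is a vertex of $T$ and $1\leq i\leq M$. A point $(x,t,z)\in X$ {\em carries\/} this label if
\[ t\in D(v)\qquad\text{and}\qquad z_i-\theta_{v,i}\geq z_j-\theta_{v,j}\ \text{ for all }j. \]
Every point carries at least one label. We say that $v$ {\em resolves\/} the block $b$ if $\type(v_j)\in I_b$ for some $j$. A vertex resolves at most $M\beta/r$ blocks. Let ${\cal T}(v,i)$ be the product subdivision of $(\R^s)^\beta$ whose $b$-th factor is $\cal F$ if $v$ resolves $b$, and is the Voronoi tiling of $P_i$ otherwise.

\begin{definition}
Let $S$ be a nonempty finite set of labels, and let $C$ be a cell, of any dimension, in the common refinement of the subdivisions ${\cal T}(v,i)$ with $(v,i)\in S$. Then $X(S,C)$ is the set of points $(x,t,z)\in X$ with $x\in C$ that carry every label in $S$.
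\end{definition}

In the next two lemmas we assume that $X(S,C)\neq\emptyset$. The vertices that occur in $S$ then span a simplex $\tau$ of $T$.

\begin{lemma}\label{strata}
For almost every choice of the numbers $e_{v,j}$, each $X(S,C)$ is a compact PL manifold of dimension $\dim C+(n-1)M-|S|+1$. Its interior consists of the points that carry no label outside $S$ and have $x$ in the relative interior of $C$.
\end{lemma}

\begin{proof}
By Lemma~\ref{manifold}, the part $X_C$ of $X$ with $x\in C$ is a PL manifold with boundary given by $x\in\partial C$. Let $Y$ be the part of $X_C$ with $t\in D(\tau)$. Consider a point of $Y$, with $t$ in the relative interior of a simplex $\tau'\supseteq\tau$ of $T$. Near this point, $X_C$ is invariant under small translations of $t$ parallel to $\tau'$. Hence it is locally a product $Y_0\times\R^{\dim\tau'}$, and the differences of the barycentric coordinates of the vertices of $\tau'$ serve as coordinates on the second factor. Here $Y_0$ is a PL manifold, and $Y$ is cut out by $|\tau|-1$ equations and $|\tau'|-|\tau|$ inequalities in independent linear coordinates. So $Y$ is a compact PL manifold of codimension $|\tau|-1$ in $X_C$. Its boundary consists of the points with $x\in\partial C$ or with $t\in D(v)$ for some $v\notin\tau$.

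For each $v\in\tau$ pick a label $(v,i_v)\in S$. Then $X(S,C)$ is defined in $Y$ by
\[ z_{i_v}-z_j\geq\theta_{v,i_v}-\theta_{v,j}\qquad(v\in\tau,\ j\neq i_v), \]
with equality in the $|S|-|\tau|$ cases where $(v,j)\in S$. The vertices of $\tau$ are distinct modulo $(n\Lambda_\Sigma)^M$, so the right-hand sides vary independently. Now apply Lemma~\ref{generic} to each of the countably many pairs $(S,C)$.
\end{proof}

Fix such a choice. The following lemma is the main step of the construction.

\begin{lemma}\label{ball}
Each $X(S,C)$ is a PL ball.
\end{lemma}

\begin{proof}
By Lemma~\ref{strata} it suffices to show that $X(S,C)$ is collapsible. We collapse it twice and then recognize what remains as a convex polytope.

For a simplex $\tau'\supseteq\tau$, let $R(\tau')$ be the set of pairs $(x,z)$ with $(x,t,z)\in X(S,C)$, where $t$ is any point of $D(\tau)$ in the relative interior of $\tau'$. This set does not depend on $t$, and it shrinks as $\tau'$ grows, by Lemmas~\ref{interval} and~\ref{heights}(a). The block $D(\tau)$ is a cone whose apex is the barycenter $o$ of $\tau$. Its other simplices come in pairs $\pi$ and $o*\pi$, where $\pi$ corresponds to a chain $\tau\subsetneq\tau_1\subsetneq\cdots\subsetneq\tau_l$. The fiber over the relative interior of either member of the pair is $R(\tau_l)$. In order of decreasing dimension, collapse $(o*\pi)\times R(\tau_l)$ onto $(o*\partial\pi)\times R(\tau_l)$. This collapses $X(S,C)$ onto a copy of $R(\tau)$.

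Let $\sigma_j$ be the projection of $\tau$ to the $j$-th factor of $\Sigma^M$, and put $c_j^\pm:=c^\pm(\sigma_j)$. Let $J$ be the set of indices $i$ that occur in $S$. For $j\notin J$, the only lower bound on $z_j$ in $R(\tau)$ is $H_j(x,c_j^-)$. The region between the graphs of two PL functions collapses onto the lower graph. So we may collapse onto $z_j=H_j(x,c_j^-)$, for each $j\notin J$ in turn. What remains is PL homeomorphic to the set $R$ of points $(x,(z_i)_{i\in J})$ with $x\in C$ and
\begin{align}
z_i&\leq H_i(x,c_i^+) && (i\in J),\label{top}\\
z_i-\theta_{v,i}&\geq z_j-\theta_{v,j} && ((v,i)\in S,\ j\in J),\label{middle}\\
z_i-\theta_{v,i}&\geq H_j(x,c_j^-)-\theta_{v,j} && ((v,i)\in S,\ 1\leq j\leq M).\label{bottom}
\end{align}
(Given (\ref{middle}), the cases $j\in J$ of (\ref{bottom}) are equivalent to $z_j\geq H_j(x,c_j^-)$ for all $j\in J$.) By Lemma~\ref{heights}(b) and (\ref{offset}), the inequalities (\ref{bottom}) imply
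\begin{equation}\label{floor}
z_i-\theta_{v,i}\geq0.7A\qquad((v,i)\in S).
\end{equation}
On the other hand, if $H_j(x,c_j^-)<G_j(x,c_j^-)$, then $G_j(x,c_j^-)-\theta_{v,j}\leq0.5A$ by Lemma~\ref{heights}(c). So $R$ is unchanged when we replace $H_j$ by $G_j$ in (\ref{bottom}).

We claim that $G_j(\cdot,c_j^-)+A\bar\omega$ is convex on $C$ for every $j$, and that $G_i(\cdot,c_i^+)+A\bar\omega$ is concave on $C$ for $i\in J$. This can be checked block by block. If some vertex of $\tau$ resolves $b$, then $x_b$ stays in one cell of $\cal F$, and the terms belonging to $b$ are affine. If no vertex of $\tau$ resolves $b$, then $I_b$ misses $\type(\sigma_j)$ for every $j$. By Lemma~\ref{interval} we then have $\gamma_b(c_j^-)=0$ and $\gamma_b(c_j^+)=1$. The terms belonging to $b$ are therefore positive multiples of $(f_j^-+\omega)(x_b)$ and $(f_i^++\omega)(x_b)$, respectively. For $i\in J$, every $x_b$ stays in one Voronoi cell of $P_i$, so the claim follows from Lemma~\ref{envelope}(a).

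For the same reason $\bar f_i^++\bar\omega$ is concave on $C$ for $i\in J$. Hence so is $H_i(\cdot,c_i^+)+A\bar\omega$, as a minimum of two concave functions. After the PL substitution $z_i':=z_i+A\bar\omega(x)$, each of (\ref{top}), (\ref{middle}) and the modified (\ref{bottom}) defines a convex set. Thus $R$ is PL homeomorphic to a convex polytope, and is collapsible.
\end{proof}

We can now state the result of this section.

\begin{theorem}\label{cellthm}
The nonempty sets $X(S,C)$ form a ball complex on $X\cong\R^d$ that has the intersection property and is invariant under $\Lambda^\beta\times(n\Lambda_\Sigma)^M$. Its $d$-cells are those with $|S|=1$ and $\dim C=s\beta$. Moreover, if $(x,t,z)$ carries a label $(v,i)$, then $\varphi_i(x_b)<1$ for all but at most $3\beta/s$ blocks.
\end{theorem}

\begin{proof}
By Lemma~\ref{strata}, a point of $X$ is interior to exactly one set $X(S',C')$. Here $S'$ is its set of labels and $C'$ is the smallest cell containing $x$. If the point also lies in $X(S,C)$, then $S'\supseteq S$ and $C'\subseteq C$, so $X(S',C')\subseteq X(S,C)$. Hence boundaries are unions of cells, and Lemma~\ref{ball} shows that we have a ball complex. The intersection of $X(S_1,C_1)$ and $X(S_2,C_2)$, if nonempty, is $X(S_1\cup S_2,C_1\cap C_2)$. Invariance is clear from the definitions.

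If a point carries $(v,i)$, then (\ref{floor}) holds there, and so $H_i(x,c^+(t_i))\geq z_i\geq\ell(c^+(t_i))+0.6A$ by (\ref{offset}). Now apply Lemma~\ref{heights}(d).
\end{proof}

\section{The number of vertices}
\label{count}

It remains to divide by a group that is as large as possible while keeping the intersection property.

\begin{lemma}\label{quotient}
There is a sublattice $\Lambda'$ of $\Lambda^\beta$, of index at most $2(2\cdot9^{12})^\beta$, such that $\Gamma:=\Lambda'\times(n\Lambda_\Sigma)^M$ has the following property. For any two cells $Y$ and $Y'$, at most one $g\in\Gamma$ satisfies $Y\cap gY'\neq\emptyset$.
\end{lemma}

\begin{proof}
It suffices to consider $d$-cells $Y$ and $Y'$, with labels $(v,i)$ and $(v',j)$, say. Suppose that $Y$ meets both $Y'$ and its image under $(\lambda,u)\in\Lambda^\beta\times(n\Lambda_\Sigma)^M$. Then $v'$ and $v'+u$ are equal or adjacent to $v$ in $T$. So the coordinates of each component of $u$ differ from one another by at most $2$, which forces $u=0$.

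There are points $p_b\in P_i$ and $q_b\in P_j$ such that $x_b\in V_i(p_b)$ on $Y$ and $x_b\in V_j(q_b)$ on $Y'$. By Lemma~\ref{layers}(a), $|\lambda_b|\leq4$ for all $b$. Apply the last part of Theorem~\ref{cellthm} to both labels at each of the two meeting points. It shows that, for all but at most $12\beta/s$ blocks, $U_i(p_b)$ meets both $U_j(q_b)$ and $U_j(q_b)+\lambda_b$. For these blocks $\lambda_b=0$, by Lemma~\ref{layers}(c).

By Lemma~\ref{lattice}(a), $\Lambda$ has at most $9^s$ vectors of length at most $4$. Hence $\lambda$ belongs to a set, independent of $Y$ and $Y'$, with at most $W:=2^\beta9^{12\beta}$ elements. Choose a prime $q$ with $W<q\leq2W$. No nonzero element of this set lies in $q\Lambda^\beta$, so a random homomorphism $\Lambda^\beta\to\Z/q\Z$ vanishes on such an element with probability $1/q$. Some homomorphism therefore vanishes on none of them, and we let $\Lambda'$ be its kernel.
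\end{proof}

\begin{theorem}\label{upper}
The torus $T^d$ has a combinatorial triangulation with at most $2^{d/2+o(d)}$ vertices.
\end{theorem}

\begin{proof}
First let $d=s\beta+(n-1)M$. By Lemma~\ref{manifold}, $X/\Gamma$ is PL homeomorphic to $T^d$. By Lemma~\ref{quotient}, every cell embeds in $X/\Gamma$, and the images of two cells are disjoint or meet in the image of a single cell. So the images form a ball complex with the intersection property.

There are $Mn^{(n-1)M}$ labels modulo $\Gamma$. Modulo $\Lambda^\beta$, each ${\cal T}(v,i)$ has at most $\rho_0^{s\beta}N_0^{M\beta/r}\leq(2\rho_0^s)^\beta$ cells of full dimension. Hence Lemma~\ref{pull} gives
\[ \mu\bigl(s\beta+(n-1)M\bigr)\leq2Mn^{(n-1)M}\bigl(4\cdot9^{12}\rho_0^s\bigr)^\beta . \]
Here $s$, $M$ and $n$ are fixed, while $\beta$ runs through an arithmetic progression. The staircase triangulation of a product with a $3$-cycle shows that $\mu(d+1)\leq3\mu(d)$, which covers the dimensions in between. Therefore
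\[ \limsup_{d\to\infty}\mu(d)^{1/d}\leq(4\cdot9^{12})^{1/s}\rho_0 . \]
This holds for every $\rho_0>\sqrt2$ and all sufficiently large $s$.
\end{proof}

\section{Sharpness}
\label{sharp}

To complete the picture we show that the exponent in Theorem~\ref{upper} cannot be lowered. This section is independent of the preceding ones and has its own notation. A {\em kernel\/} on a set is a symmetric nonnegative matrix $K$ with finitely many nonzero entries in each row. The next lemma cuts a periodic kernel across one direction and gains a factor $\sqrt2$.

\begin{lemma}\label{descent}
Let $\Z$ act freely on a set $W$ with finitely many orbits, and let $h:W\to\R$ increase by $1$ under the generator. Let $K$ be an invariant kernel on $W$, and suppose that $K\rho<\lambda\rho$ pointwise, for some $\lambda>0$ and some invariant function $\rho>0$. Then there is a function $\tau:W\to\R$, with the same sign as $h$ wherever $|h|$ is large, such that
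\[ \sqrt2\sum_{a,b}K(a,b)\,e^{-\tau_a\tau_b/2}f_af_b\leq\lambda\sum_af_a^2 \]
for all finitely supported $f\geq0$.
\end{lemma}

\begin{proof}
Put $w(a,b):=\rho_a\rho_bK(a,b)$, and add a small positive constant whenever $|h(a)-h(b)|\leq1$, so that still $\sum_bw(a,b)\leq\lambda\rho_a^2$. Call $a$ and $b$ {\em neighbors\/} if $w(a,b)>0$. This makes $W$ a connected graph. For independent standard Gaussian variables $Z$ and $Z'$, let
\[ J(x,y):=\Ex\bigl(|x+Z|+|y+Z'|-|x+y+Z+Z'|\bigr). \]
The integrand is $2\min(|x+Z|,|y+Z'|)$ if $x+Z$ and $y+Z'$ have opposite signs, and is $0$ otherwise. So $J$ is bounded below by a positive constant where $xy\leq0$. It extends continuously to $[-\infty,\infty]^2$, and is infinite only at $(\pm\infty,\mp\infty)$.

Consider the energy ${\cal E}(\tau):=\sum_{a,b}w(a,b)J(\tau_a,\tau_b)$ on the real functions $\tau$ that have the sign of $h$ outside a finite set. It is finite for $\tau=h$. Take a minimizing sequence. The number of pairs of neighbors with $\tau_a\tau_b\leq0$ is bounded along it. After passing to a subsequence, these pairs form a fixed number of groups of bounded diameter whose mutual distances tend to infinity. The sign is constant in the gaps between groups, so some group has a negative gap below it and a positive gap above it. Translate this group to a bounded position and pass to a pointwise limit $\tau:W\to[-\infty,\infty]$.

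The limit has finite energy, by Fatou's lemma, and it is nonpositive far below and nonnegative far above. No replacement of finitely many of its values by real numbers lowers the energy. Otherwise the same replacement would take the minimizing sequence below the infimum.

We claim that $\tau$ is finite. If it takes the value $+\infty$, then some $a$ with $\tau_a=+\infty$ has a neighbor with a smaller value, and that value is finite because ${\cal E}(\tau)<\infty$. Replace $\tau_a$ by a real number $x$. With $Q(x):=\Pr(Z>x)$, the derivative of the energy in $x$ is
\[ 4\sum_bw(a,b)\Bigl(Q\bigl((x+\tau_b)/\sqrt2\bigr)-Q(x)\Bigr). \]
This is positive for large $x$, since $Q((x+y)/\sqrt2)/Q(x)\to\infty$ for every real $y$. So a large finite $x$ lowers the energy, a contradiction. The value $-\infty$ is excluded in the same way. As the energy is finite, $\tau$ has only finitely many zeros, and so it has the required signs.

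The second derivative of ${\cal E}$ at $\tau$ in a finitely supported direction $u$ is nonnegative. This says that
\[ \frac1{\sqrt\pi}\sum_{a,b}w(a,b)\,e^{-(\tau_a+\tau_b)^2/4}(u_a+u_b)^2\leq2\sqrt{\frac2\pi}\,\sum_{a,b}w(a,b)\,e^{-\tau_a^2/2}u_a^2 . \]
Now use $(u_a+u_b)^2\geq4u_au_b$ and take $u_a:=f_a\,e^{\tau_a^2/4}/\rho_a$.
\end{proof}

\begin{theorem}\label{lower}
A triangulation of $T^d$, combinatorial or not, has at least $2^{d/2}$ vertices.
\end{theorem}

\begin{proof}
Suppose there are $N$ vertices, and lift the triangulation to $\R^d$. Let $V_0\subset\R^d$ be the lifted vertex set, and let $D$ bound the diameters of the lifted simplices. Put $K_0(a,b):=1$ if $a$ and $b$ are equal or adjacent, and $K_0(a,b):=0$ otherwise. The row sums of $K_0$ are at most $N$. Fix numbers $N<\lambda_0<\cdots<\lambda_d$, and let $\Gamma_i\cong\Z^{d-i}$ be the group of integer translations in the last $d-i$ coordinates.

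We construct $\Gamma_i$-invariant sets $V_i\subseteq V_{i-1}$ with finitely many orbits, together with invariant kernels $K_i$ on $V_i$ that satisfy $K_i\rho<\lambda_i\rho$ for some invariant $\rho>0$. For $i=0$ take $\rho=1$. For $i\geq1$, apply Lemma~\ref{descent} to $W=V_{i-1}/\Gamma_i$, with $h$ the $i$-th coordinate and with the kernel obtained by summing $K_{i-1}$ over orbits. We get a $\Gamma_i$-invariant function $\tau_i$ on $V_{i-1}$ such that $\tau_i(a)$ has the sign of $a_i$ whenever $|a_i|\geq R_i$, for some large $R_i$. Define
\[ V_i:=\{a\in V_{i-1}\mid|a_i|\leq R_i+D\},\qquad K_i(a,b):=\sqrt2\,e^{-\tau_i(a)\tau_i(b)/2}K_{i-1}(a,b). \]
By the lemma, the matrix induced by $K_i$ on the finite set $V_i/\Gamma_i$ has spectral radius at most $\lambda_{i-1}$. So $\rho:=\sum_{l\geq0}(K_i/\lambda_i)^l\,1$ converges and has the required property.

Extend $\tau_i$ to $V_0$ by setting $\tau_i(a):=a_i$ outside $V_{i-1}$. For $x\in\R^d$ let $p_x(a)$ be the barycentric coordinates of $x$, and put $g_i(x):=\sum_ap_x(a)\tau_i(a)$. Then $g_i(x)$ has the sign of $x_i$ when $|x_i|$ is large. By the Poincar\'e--Miranda theorem, $g_1,\ldots,g_d$ have a common zero $x$. Since $g_i(x)=0$, every vertex $a$ in the support of $p_x$ has $|a_i|\leq R_i+D$. So this support lies in $V_d$. It spans a simplex, and hence Jensen's inequality gives
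\[ \lambda_d\geq\sum_{a,b}K_d(a,b)\,p_x(a)p_x(b)\geq2^{d/2}\exp\Bigl(-\frac12\sum_ig_i(x)^2\Bigr)=2^{d/2}. \]
Finally, let $\lambda_d$ tend to $N$.
\end{proof}

Theorems~\ref{upper} and~\ref{lower} together determine the growth rate.

\begin{corollary}
We have $\lim_{d\to\infty}\mu(d)^{1/d}=\sqrt2$, and the limit is the same if non-combinatorial triangulations are allowed.
\end{corollary}

In particular, the K\"uhnel--Lassmann tori have $\mu(d)^{2-o(1)}$ vertices. Our construction is asymptotic. It gives no explicit bound for the term $o(d)$, and it says nothing about small cases such as the $31$-vertex triangulation of $T^4$. We do not know whether $\mu(d)/2^{d/2}$ is bounded by a polynomial in $d$.

\end{document}
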